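\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{fed}{\textbf{Definition}}[section]
\newtheorem{thm}[fed]{\textbf{Theorem}}
\newtheorem{lemma}[fed]{\textbf{Lemma}}
\newtheorem{rem}[fed]{\textbf{Remark}}
\newtheorem{prop}[fed]{\textbf{Proposition}}
\newtheorem{cor}[fed]{\textbf{Corollary}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\Col}{\mathcal{C}}
\newcommand{\pf}{\noindent\textbf{Proof: }}
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}
\title{Uniqueness of the orbit with a given binary code and ergodicity in the planar anisotropic Kepler problem with large mass ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the planar anisotropic Kepler problem, the code of an orbit records on which side of the centre it successively crosses the heavy axis. Gutzwiller conjectured in 1973 that orbits and codes correspond one-to-one, and his semiclassical quantization of the problem treats the flow as ergodic. For all sufficiently large mass ratios and all negative energies, we use Moser coordinates to count the consecutive collision orbits exactly, and we prove both the conjecture and the ergodicity.
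\end{abstract}

\section{Introduction}

The purpose of this note is to prove that a strongly anisotropic Kepler problem is completely chaotic. Its orbits are classified by binary sequences, all its periodic orbits are hyperbolic, and its flow is ergodic with positive metric entropy.

The problem comes from solid state physics. An electron bound to a donor impurity in a semiconductor moves in a Coulomb field, but its effective mass depends on the direction. On the basis of numerical computations, Gutzwiller \cite{gu73} proposed that the planar orbits of negative energy correspond one-to-one and continuously to binary sequences. The system then became the original testing ground of his trace formula. There one sums over periodic orbits by summing over periodic sequences, and the classical motion is taken to be ergodic \cite{gu80,gu90}.

For mass ratios above $9/8$, the existence of orbits with prescribed codes was established by Gutzwiller \cite{gu77} and Devaney \cite{de78}, see also Casasayas and Llibre \cite{cl}. These arguments are topological. They leave open whether a code belongs to a single orbit or to a whole island of stability. Islands do appear numerically at weak anisotropy. They were found by Broucke \cite{br}, and Contopoulos and Harsoula \cite{ch} followed stable orbits up to a mass ratio of about $1.75$. The conjecture is therefore one about strong anisotropy, where it has been tested extensively by Kubo, Shimada and Sumiya \cite{ks,kss}. Recent rigorous work concerns positive energy \cite{yu}, or periodic orbits of the spatial problem with nonzero angular momentum \cite{hoqy,ss}. To our knowledge there was no mass ratio for which uniqueness, ergodicity, or even positivity of the metric entropy had been proved.

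Our starting point is the approach of Frauenfelder and Zhao \cite{fz} to the restricted three-body problem. Following Moser \cite{mo} they regard momentum as position, so that collisions move to infinity in the base, and they study consecutive collision orbits as chords of the collision set. We do the same along the heavy axis. In \cite{fz} the chords are produced by Floer homology. Here the flow does not extend smoothly over collisions, and we need an exact count, so the homological argument is replaced by a monotonicity property which becomes visible in Moser's coordinates. The chords then form a dense grid which pins down all other orbits.

\section{Binary codes}

After a linear rescaling, the planar anisotropic Kepler problem with mass ratio $\mu>1$ has the Hamiltonian
$$H=\frac{p_x^2+p_y^2}{2}-\frac1R,\qquad R=\sqrt{x^2+\mu y^2}.$$
The $x$-axis is the \emph{heavy axis}. All negative energies are equivalent by scaling, and we work on $M=H^{-1}(-1)$. There $R\le1$, and the Liouville measure is finite. Two orbits lie in the heavy axis, and we call them \emph{axial}. Every other orbit crosses this axis transversally whenever it meets it.

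\begin{fed}
The \emph{code} of a non-axial orbit is the sequence of the signs of $x$ at its successive crossings of the heavy axis. A sequence of signs, indexed by a possibly empty interval of $\mathbb{Z}$, is \emph{admissible} if it is not constant on any infinite subinterval.
\end{fed}

Since $\ddot y=-\mu y/R^3$, Sturm comparison shows that a maximal time interval on which $y\ne0$ has length at most $\pi/\sqrt\mu$. At each of its ends there is a crossing or a collision. As $|y|$ is strictly concave on it, it contains exactly one turning point, where $p_y=0$. We identify orbits which differ by the reflection $(y,p_y)\mapsto(-y,-p_y)$, so that the turning points form the surface
$$\Gamma=\{p_y=0,\ y>0\}\subset M.$$
It is the disjoint union of the set $\Col$ of points whose orbit collides before the next crossing, and of the two open sets $\Gamma_\pm$ of points whose next crossing has $\pm x>0$. Let $\iota\colon\Gamma\to\Gamma$ be the time reversal $p_x\mapsto-p_x$. Passing to the next turning point defines a diffeomorphism
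$$T\colon\Gamma\setminus\Col\to\Gamma\setminus\iota\Col,\qquad T^{-1}=\iota T\iota,$$
which preserves the area form $dx\wedge dp_x$.

The \emph{future} of $z\in\Gamma$ is the sequence $a_0,a_1,\dots\in\{\pm1\}$ defined by $T^nz\in\Gamma_{a_n}$. It stops when $T^nz\in\Col$. The \emph{past} of $z$ is the future of $\iota z$. Following Gutzwiller we put
$$F^+(z)=\sum_n a_n2^{-n-1},\qquad F^-(z)=F^+(\iota z).$$
Our main result is the following.

\begin{thm}\label{main}
There exists $\mu_0$ such that the following holds for every $\mu\ge\mu_0$.
\begin{description}
\item[(i)] The code is a bijection from the non-axial orbits, up to time shift and reflection, onto the admissible sequences, up to index shift. An orbit begins (ends) in a collision if and only if its code terminates to the left (right).
\item[(ii)] The map $F=(F^+,F^-)$ is a homeomorphism from $\Gamma$ onto $(-1,1)^2$. It conjugates $T$ to the baker's transformation
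$$(r_+,r_-)\mapsto\big(2r_+-a,\tfrac12(r_-+a)\big),\qquad a=\operatorname{sign}r_+,\quad r_+\neq0.$$
Every periodic orbit is hyperbolic.
\item[(iii)] The map $T$ is a Kolmogorov automorphism with respect to area. The flow on $M$ is ergodic and has positive entropy with respect to the Liouville measure.
\end{description}
\end{thm}

\begin{rem}
In particular $T^n$ has exactly $2^n-2$ fixed points. Up to reflection there are exactly $2^n$ non-axial consecutive collision orbits with $n$ crossings. Periodic orbits and consecutive collision orbits are both dense in $M$.
\end{rem}

The main step is to find global coordinates on $\Gamma$ in which all four entries of $DT$ are positive. Monotonicity of $F^\pm$ in closely related coordinates has been observed numerically and proposed as an explanation of the conjecture \cite{ks,kss}. The difficulty is to prove it uniformly up to the collisions, where $T$ is discontinuous and is not a small perturbation of anything integrable. The remaining steps use known ideas. Devaney \cite{de81} used invariant quadrants to conjugate an explicit planar map to the baker's transformation. Invariant cones give Lyapunov exponents by Wojtkowski's argument \cite{wo}, and they were combined with Pesin theory to prove ergodicity by Burns and Gerber \cite{bg}.

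We do not compute $\mu_0$. In particular, we do not claim the theorem for the mass ratios of silicon and germanium, which are about $4.8$ and $19.5$.

\section{The Moser coordinates}

We treat $p_x$ as a position, compactify its range by stereographic projection, and treat $x$ as the conjugate momentum. Put
$$p_x=\sqrt2\tan U=\sqrt2\sinh\psi,\qquad X=x\big(1+\tfrac12p_x^2\big),\qquad\sigma=\sin U=\tanh\psi.$$
Then $x\,dp_x=\sqrt2\,X\,dU$, and the axial orbits become the lines $X=\pm1$. This is Moser's regularization of the motion along the heavy axis. The pair $(X,U)$ was already used by Gutzwiller \cite{gu77}.

For the transverse motion we use a blow-up of McGehee type \cite{mc,de78}. Let $\e=\mu^{-1/2}$, $c=\cos\varphi$, $s=\sin\varphi$, and
$$x=Rc,\quad y=\e Rs,\quad u=\sqrt R\,p_x,\quad v=\sqrt R\,p_y,\quad dt=\e R^{3/2}d\tau.$$
A prime on a function of time denotes $d/d\tau$. With $\rho=\e uc+vs$ the equations of motion are
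\begin{equation}\label{ode}
\varphi'=vc-\e us,\qquad u'=-\e c+\tfrac12\rho u,\qquad v'=-s+\tfrac12\rho v,\qquad R'=\rho R,
\end{equation}
and the energy relation is $u^2+v^2+2R=2$. In the variables $(\varphi,u,v,\zeta)$ with $\zeta=\sqrt{2R}$ this is a smooth flow on the closed manifold $S^1\times S^2$, in which $M=\{\zeta>0\}$. It preserves the smooth volume $|\zeta|^{-1}d\varphi\,du\,dv$, which on $M$ is a constant multiple of $d\tau/dt$ times the Liouville measure.

By \cite{de78}, an orbit which ends in a collision converges to one of the rest points
$$(c,s,u,v)=(\pm1,0,\mp\sqrt2,0),\qquad(c,s,u,v)=(0,\pm1,0,\mp\sqrt2).$$
At the first two, the linearization in $(s,v)$ has trace $\e/\sqrt2>0$ and determinant $1-\e^2>0$, so only the axial orbits converge to them. Hence the crossings of a non-axial orbit cannot accumulate at a collision. This already proves the last sentence of Theorem~\ref{main}(i).

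The two sets of variables are linked by the function
$$w=1-\tfrac12v^2=R\cosh^2\psi,$$
for which $X=cw$ and $u=\sigma\sqrt{2w}$. From (\ref{ode}) we get
\begin{equation}\label{slow}
w'=\rho w-\e uc,\qquad X'=\e u(w-c^2),\qquad\psi'=-\frac{\e c}{\sqrt{2w}}.
\end{equation}
On $\Gamma$ we have $w=1$, and on the surface of crossings $\Sigma=\{y=0,\ p_y<0\}$ we have $w=|X|$. So $(X,\psi)$ are coordinates on both surfaces, with $\Gamma=\{|X|<1\}$ and $\Sigma=\{0<|X|<1\}$. The area of $\Gamma$ is finite. Following the flow down to the next crossing gives a diffeomorphism $h\colon\Gamma\setminus\Col\to\Sigma$. If $\iota(X,\psi)=(X,-\psi)$ on both surfaces, then by reversibility
\begin{equation}\label{Th}
T=\iota\,h^{-1}\iota\,h.
\end{equation}
We shall also use the symmetry $(X,\psi)\mapsto(-X,-\psi)$, which exchanges $\Gamma_+$ and $\Gamma_-$.

\section{Monotonicity of the return map}

For a constant $\kappa\in(0,1)$ to be chosen below, let
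$$\xi=\frac{X\cosh^\kappa\psi}{\sqrt{1-X^2}}.$$
The coordinates $(\xi,\psi)$ identify $\Gamma$ with $\R^2$. Segments and convexity in $\Gamma$ refer to these coordinates. We write $z<z'$ if $z\ne z'$ and both coordinates of $z'-z$ are nonnegative, and we use the same notation for tangent vectors. With $\nu(X)=X(1-X^2)$, the form $d\xi$ is a positive multiple of
$$\beta=dX+\kappa\sigma\nu(X)\,d\psi.$$
Thus the cone of vectors $V>0$ is spanned by
$$V_1=\partial_X,\qquad V_2=\partial_\psi-\kappa\sigma\nu(X)\,\partial_X.$$
Put $\theta=\e^{5/4}$. We call $z\in\Gamma$ \emph{close} if $z\in\Col$ or $|X(hz)|<\theta$.

\begin{prop}\label{key}
There is $\kappa\in(0,1)$ such that the following holds for all sufficiently small $\e$.
\begin{description}
\item[(i)] If $z$ is not close, then all entries of $Dh(z)$ are positive in the coordinates $(\xi,\psi)$ on $\Gamma$ and on $\Sigma$.
\item[(ii)] The close points lie in the strip $|X+\frac\pi2\e\sigma|\le\e$. If $z\notin\Col$ is close and $V>0$, then $Dh(z)V=(\delta x,\delta p_x)$ satisfies
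$$\delta x>0,\qquad\delta p_x\ge\tfrac1{10}\,\e\,|x|^{-3/2}\delta x.$$
\item[(iii)] Every $z_0\in\Col$ has a convex neighbourhood consisting of close points, in which $z>z_0$ implies $z\in\Gamma_+$ and $z<z_0$ implies $z\in\Gamma_-$.
\end{description}
\end{prop}

\begin{cor}\label{pos}
All entries of $DT$ are positive in the coordinates $(\xi,\psi)$.
\end{cor}
\pf By (\ref{Th}) we have $h(\iota Tz)=\iota hz$, so $z$ is close if and only if $\iota Tz$ is. On $\Sigma$ use the coordinates $(x,p_x)$ if they are close, and $(\xi,\psi)$ otherwise. Then $Dh$ has positive entries at both points, and $D\iota=J=\operatorname{diag}(1,-1)$. If a $2\times2$ matrix $P$ has positive entries and positive determinant, then $JP^{-1}J$ has positive entries. Now apply (\ref{Th}). \epf

The rest of this section proves Proposition~\ref{key}. We choose four small constants in the order
$$\kappa,\qquad b,\qquad X_*,\qquad\e,$$
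each one small in terms of the previous ones. Unless stated otherwise, $C$ and $O(\cdot)$ involve absolute constants, while $O_b(\cdot)$ may depend on $b$.

\subsection{The first order in $\e$}

In the variables $(\varphi,v,\sigma)$ the equations of motion, including the right hand side of the equation for $\psi$, are smooth for $w>0$, $|\sigma|\le1$ and $\e\ge0$. For $\e=0$ the functions $X$ and $\psi$ are constant. On the way from $\Gamma$ to $\Sigma$, the function $w$ then decreases from $1$ to $|X|$ according to
$$w'=-\sqrt{2(1-w)(w^2-X^2)}.$$
By (\ref{slow}), when the orbit starting at $(X,\psi)\in\Gamma$ has reached the level $w$, the increments of $X$ and $\psi$ are to first order $\e\sigma A(X,w)$ and $\e B(X,w)$, where
\begin{equation}\label{AB}
A=\int_w^1\frac{(t^3-X^2)\,dt}{t^{3/2}\sqrt{(1-t)(t^2-X^2)}},\qquad
B=-\int_w^1\frac{X\,dt}{2t^{3/2}\sqrt{(1-t)(t^2-X^2)}}.
\end{equation}
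For $0<X\le1$ define
$$j(X)=\int_X^1\frac{\sqrt{t^2-X^2}}{2t^{3/2}\sqrt{1-t}}\,dt.$$

\begin{lemma}\label{conv}
We have $A(X,X)=j(X)$ and $B(X,X)=j_X(X)$ for $0<X<1$. The function $j$ is smooth on $(0,1]$, and
$$j(1)=0,\qquad0<-j_X\le CX^{-1/2},\qquad0<j_{XX}\le CX^{-3/2}.$$
\end{lemma}
\pf The integrands of $j$ and $A$ differ by the $t$-derivative of $\sqrt{(t^2-X^2)(1-t)/t}$, and this function vanishes at $t=X$ and $t=1$. The formula for $B$ follows by differentiating $j$. The substitution $X/t=g=X+(1-X)r$ gives
$$-j_X=\frac1{2\sqrt X}\int_0^1\frac{g}{\sqrt{1+g}}\,\frac{dr}{\sqrt{r(1-r)}}.$$
Differentiating and using $X(1-r)=g-r$, we get
$$j_{XX}=\frac1{4X^{3/2}}\int_0^1\frac{2r-g(1-r)}{(1+g)^{3/2}}\,\frac{dr}{\sqrt{r(1-r)}}.$$
For $0\le g\le1$ we have $g(1+g)^{-3/2}\le2^{-3/2}\le(1+g)^{-3/2}$. Hence the first factor of the last integrand is at least $2^{-3/2}(3r-1)$, and the integral is at least $2^{-5/2}\pi>0$. The other assertions can be read off from the formulas. \epf

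Since $j$ is convex with $j(1)=0$ and $j_X(1)<0$, we have $j\ge(1-X)/C$, and $(1-X)/j$ is increasing. Writing $\nu/j=X(1+X)\cdot(1-X)/j$ we obtain
$$j\nu_X-\nu j_X=j^2(\nu/j)_X\ge(1-X)j.$$
As $\nu\le2X(1-X)$, Lemma~\ref{conv} allows us to fix $\kappa\in(0,1)$ such that $\kappa\nu|j_X|\le j/2$ and $\kappa\nu^2j_{XX}\le(1-X)j/2$ on $(0,1]$. Then
\begin{equation}\label{G}
G:=(1-\sigma^2)(j+\kappa\nu j_X)+\kappa\sigma^2(j\nu_X-\nu j_X-\kappa\nu^2j_{XX})\ \ge\ \frac\kappa C(1-X)(1-\sigma^2X).
\end{equation}

\subsection{Passages far from the centre}

Here we treat starting points with $|X|\ge X_*$, where $X_*>0$ is arbitrary and fixed. By symmetry let $X\ge X_*$. In this subsection constants may depend on $X_*$.

For small $\e$ the orbit reaches $\Sigma$, at a point $(X_1,\psi_1)$. The functions $X_1$ and $\psi_1-\psi$ are smooth in $(X,\sigma,\e)$, up to and including $X=1$, $\sigma=\pm1$ and $\e=0$. Only $X=1$ needs a comment. Near it, use polar coordinates in the $(\varphi,v)$-plane, whose origin is invariant. The polar angle rotates with nonzero speed, so both functions are smooth in the initial value of $\varphi$. They are even in $\varphi$ by the reflection symmetry, hence smooth in $X=\cos\varphi$.

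By Lemma~\ref{conv},
$$X_1=X+\e\sigma j(X)+O(\e^2),\qquad\psi_1=\psi+\e j_X(X)+O(\e^2),$$
with smooth remainders. In particular the starting point lies in $\Gamma_+$ and is not close. Three entries of $Dh$ are evidently positive:
$$\beta(Dh\,V_1)=1+O(\e),\quad d\psi(Dh\,V_2)=1+O(\e),\quad d\psi(Dh\,V_1)=\e j_{XX}+O(\e^2).$$
With $\sigma_1=\tanh\psi_1$, the fourth one is
$$Z=\beta(Dh\,V_2)=V_2X_1+\kappa\sigma_1\nu(X_1)\,V_2\psi_1.$$
Since $\partial_\psi=(1-\sigma^2)\partial_\sigma$, this is a smooth function of $(X,\sigma,\e)$, and expanding it gives $Z=\e G+O(\e^2)$.

The lower bound (\ref{G}) degenerates at $X=1$, but so does the remainder. At $X=1$ we have $X_1=1$, so $Z=0$. At $\sigma=\pm1$ we have $\sigma_1=\sigma$, so
$$Z=\pm\kappa\big(\nu(X_1)-\nu(X)\,\partial_XX_1\big)+O\big((1-X)^2\big)=O\big((1-X)^2\big).$$
Thus $Z/(1-X)$ is smooth and vanishes at $(X,\sigma)=(1,\pm1)$ for every $\e$. Its derivatives in $\e$ vanish there too. As $1-\sigma^2X\ge\max(1-\sigma^2,1-X)$, Taylor's formula yields
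$$Z=\e G+O\big(\e^2(1-X)(1-\sigma^2X)\big).$$
By (\ref{G}) this is positive for $X<1$ and small $\e$. This proves the proposition for $|X|\ge X_*$.

\subsection{Passages near the centre}

Now let the orbit start at $(X_0,\psi_0)\in\Gamma$ with $|X_0|\le X_*$. It reaches the level $w=b$ transversally, with $s$ near $1$, and we take this moment as $\tau=0$. All statements below refer to the times $\tau\ge0$ up to the next crossing, or to all $\tau\ge0$ if there is none.

\medskip\noindent\textbf{Step 1: Decay of $w$.}
As long as $w\le2b$ we have $v\le-1$, and by (\ref{ode}) and (\ref{slow})
$$(\sqrt w)'=\tfrac12vs\sqrt w-\frac{\e\sigma cv^2}{2\sqrt2}\le-\tfrac12s\sqrt w+\e,\qquad s'=vc^2-\e ucs.$$
If $s\le\frac12$, then $s'\le-\frac12$, and the crossing follows within time $1$. So $s>\frac12$ except during the last unit of time, and for $\tau_1\le\tau_2$
\begin{equation}\label{decay}
\sqrt{w(\tau_2)}\le\min\{1,2e^{-(\tau_2-\tau_1)/4}\}\sqrt{w(\tau_1)}+5\e.
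\end{equation}
In particular the bound $w\le2b$ persists.

If the starting point is not close, let $\tau_*$ be the time of crossing. If it is close, let $\tau_*$ be the first time at which $w=\theta$. For a collision orbit this time exists by (\ref{decay}), because $\e=o(\sqrt\theta)$. In both cases $w\ge\theta/4$ on $[0,\tau_*]$, again by (\ref{decay}). On this interval the term $5\e$ can therefore be absorbed into the left hand side of (\ref{decay}), which gives
\begin{equation}\label{int}
\int_0^{\tau_*}\sqrt w\,d\tau\le C\sqrt b,\qquad\int_0^{\tau_*}w^{-3/2}d\tau\le C\theta^{-3/2}.
\end{equation}

\medskip\noindent\textbf{Step 2: The linearized flow.}
We compare neighbouring orbits at equal heights $y$. At the crossing this gives $Dh$. On $\delta y=0$ the energy relation reads $p_y\delta p_y=-S$, where $S=xR^{-3}\delta x+p_x\delta p_x$. Linearizing $dx/dy=p_x/p_y$ and $dp_x/dy=-x/(R^3p_y)$ we find
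$$\frac{d}{dt}\delta x=\delta p_x+\frac{p_xS}{p_y^2},\qquad\frac{d}{dt}\delta p_x=\frac{3c^2-1}{R^3}\,\delta x-\frac{xS}{R^3p_y^2}.$$
Since $\cosh^2\!\psi\;\delta x=\delta X-2\sigma X\delta\psi$, the rescaled slope of a variation is
\begin{equation}\label{kdef}
k:=R^{3/2}\frac{\delta p_x}{\delta x}=\frac{\sqrt2\,w^{3/2}\,\delta\psi}{\delta X-2\sigma X\delta\psi}.
\end{equation}
The linearized equations become
\begin{equation}\label{ric}
k'=\tfrac32\rho k+\e\Big(3c^2-1-k^2-\frac{(c+uk)^2}{v^2}\Big),\qquad
\frac{(\delta x)'}{\delta x}=\e\Big(k+\frac{u(c+uk)}{v^2}\Big).
\end{equation}
For nearly vertical variations we use instead
$$m=\frac{\sqrt2\,w^{3/2}}k=\frac{\delta X}{\delta\psi}-2\sigma X,\qquad
\eta=\frac{\delta X}{\delta\psi}+\kappa\sigma\nu(X).$$
Note that $\eta\,\delta\psi$ is the value of $\beta$ on the variation. From (\ref{slow}) and (\ref{ric}),
$$\frac{m'}\e=\sqrt2\,w^{3/2}\Big(1+\frac{u^2}{v^2}\Big)+ucm\Big(\frac2{v^2}-\frac3{2w}\Big)-\Big(3c^2-1-\frac{c^2}{v^2}\Big)\frac{m^2}{\sqrt2\,w^{3/2}}.$$
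We have $|u|\le\sqrt{2w}$ and $|X|\le w$. So $|\eta-m|\le3w$, and $|(\eta-m)'|\le C\e\sqrt w$ by (\ref{slow}). Consequently
\begin{equation}\label{eta}
|\eta'|\le C\e\big(\sqrt w+\eta^2w^{-3/2}\big).
\end{equation}

\medskip\noindent\textbf{Step 3: The values at $\tau=0$.}
Up to the level $w=b$ the flow is a smooth perturbation of the case $\e=0$, so (\ref{AB}) applies. The function $A$ is even in $X$, the function $B$ is odd in $X$, and
$$A(0,b)=\tfrac\pi2+O(b^{3/2}),\quad bA_w(0,b)=O(b^{3/2}),\quad B_X(0,b)=-\tfrac13b^{-3/2}\big(1+O(b)\big).$$
Since $y/\e=\sqrt{w^2-X^2}/\cosh^2\psi$, the condition $\delta y=0$ determines $\delta w$ smoothly. For $\e=X_0=0$ it gives $\delta w=2\sigma_0b\,\delta\psi_0$. Hence at $\tau=0$, for bounded initial variations and up to errors $O_b(\e X_*+\e^2)$,
\begin{align*}
X&=X_0+\e\sigma_0\big(\tfrac\pi2+O(b^{3/2})\big),&
\delta X&=\delta X_0+\e\big(\tfrac\pi2(1-\sigma_0^2)+O(b^{3/2})\big)\delta\psi_0,\\
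\psi&=\psi_0,&
\delta\psi&=\delta\psi_0-\tfrac13\e b^{-3/2}\big(1+O(b)\big)\delta X_0.
\end{align*}
Let an index $i$ refer to the variation with initial value $V_i$. At $\tau=0$ we obtain $\delta x_1>0$, $\delta\psi_2>0$ and
\begin{align*}
k_1/\e&=-\tfrac{\sqrt2}3+O(b)+O_b(X_*+\e),\\
\eta_2/\e&=\tfrac\pi2(1-\sigma_0^2+\kappa\sigma_0^2)+O(b^{3/2})+O_b(X_*+\e).
\end{align*}
With our order of choices this implies
\begin{equation}\label{init}
k_1(0)>-\tfrac12\e,\qquad\kappa\e\le\eta_2(0)\le2\e.
\end{equation}

\medskip\noindent\textbf{Step 4: A barrier for $V_1$.}
Put
$$k_0=\e\Big(\frac sv+\frac1{10}\Big).$$
At $\tau=0$ the quotient $s/v$ is near $-1/\sqrt2$, so $k_0(0)<-\frac12\e<k_1(0)$. By (\ref{ode}),
$$\Big(\frac sv\Big)'-\frac32\,\rho\,\frac sv=c^2-2s^2+\frac{s^2}{v^2}+O(\e).$$
Therefore, at any moment when a solution $k$ of (\ref{ric}) equals $k_0$,
$$(k-k_0)'=\e\Big(1-\frac1{v^2}+\frac3{20}vs+O(\e)\Big)\ge\e\Big(\frac12-\frac{3\sqrt2}{20}-C(b+\e)\Big)>0.$$
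So a solution above $k_0$ stays above $k_0$. It cannot escape to $+\infty$ in finite time, because the quadratic term in (\ref{ric}) is negative. Hence the condition
\begin{equation}\label{inv}
\delta x>0\quad\text{and}\quad k>k_0
\end{equation}
persists once it holds. For $V_1$ it holds at all times $\tau\ge0$. At a crossing we have $k_0=\e/10$ and $R=|x|$, so that (\ref{inv}) implies the inequalities in (ii).

\medskip\noindent\textbf{Step 5: Control of $V_2$.}
As long as $\tau\le\tau_*$ and $|\eta_2|\le3\e$, the estimates (\ref{int}) and (\ref{eta}) give
$$|\eta_2(\tau)-\eta_2(0)|\le C\e\big(\sqrt b+\e^2\theta^{-3/2}\big)=C\e\big(\sqrt b+\e^{1/8}\big)<\tfrac12\kappa\e.$$
By (\ref{init}) and continuity, $\frac12\kappa\e\le\eta_2<3\e$ on all of $[0,\tau_*]$. In particular $\delta\psi_2$ stays positive on this interval.

\medskip\noindent\textbf{Proof of Proposition~\ref{key}: }
It remains to treat $|X_0|\le X_*$. We use that the linearized flow preserves orientation.

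(i) Here $\tau_*$ is the time of crossing. By Step 5, both $\beta$ and $d\psi$ are positive on $Dh\,V_2$. By Step 4, $d\psi$ is positive on $Dh\,V_1$. Since $(\beta\wedge d\psi)(Dh\,V_1,Dh\,V_2)>0$, also $\beta(Dh\,V_1)>0$.

(ii) Here $|X(\tau_*)|\le w(\tau_*)=\theta$, and $|X(\tau_*)-X(0)|\le C\e\sqrt b$ by (\ref{slow}) and (\ref{int}). With Step 3 we get
$$|X_0+\tfrac\pi2\e\sigma_0|\le\theta+C\e\sqrt b+O_b(\e X_*+\e^2)\le\e.$$
At time $\tau_*$ we have $m_2\ge\frac12\kappa\e-3\theta>0$, and therefore $\delta x_2>0$. By orientation, $k_2>k_1>k_0$ at this time. So from $\tau_*$ on, (\ref{inv}) holds for both $V_1$ and $V_2$, and hence for every $V>0$.

(iii) By (ii) we have $|X(z_0)|<X_*$. By (\ref{decay}) the orbit of $z_0$ has $w<\theta/16$ at some height $y_0>0$. The same then holds for all $z$ in a convex neighbourhood of $z_0$. By (\ref{decay}) these points are close, and their orbits pass the heights $y\le y_0$ after the time $\tau_*$.

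Let $z>z_0$ lie in this neighbourhood. For $0\le\lambda\le1$ let $x(\lambda,y)$ be the value of $x$ at height $y$ on the orbit of $z_0+\lambda(z-z_0)$. We have just seen that $\delta x=\partial_\lambda x$ satisfies (\ref{inv}) for $0<y\le y_0$. So (\ref{ric}) gives $(\log\delta x)'\ge-C\e\ge-\frac12$, whereas $(\log y)'=v/s\le-1$. Thus there is $c_0>0$ with
$$x(1,y)-x(0,y)\ge c_0\sqrt y,\qquad0<y\le y_0.$$
Along an orbit starting in $\Col$ we have $s>\frac12$, hence $|x|\le2y/\e$. This applies to $z_0$, so it cannot apply to $z$. Therefore the orbit of $z$ crosses the axis, and letting $y\to0$ shows that $z\in\Gamma_+$. The case $z<z_0$ is symmetric. \epf

\section{Existence and uniqueness of orbits}

From now on $\e$ is so small that Proposition~\ref{key} holds.

\subsection{Consecutive collision orbits}

\begin{lemma}\label{graph}
There is a continuous, strictly decreasing bijection $\gamma\colon\R\to\R$ such that $\Col=\{\xi=\gamma(\psi)\}$ and $\Gamma_\pm=\{\pm(\xi-\gamma(\psi))>0\}$.
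\end{lemma}
\pf Consider a segment with direction $V>0$. By Proposition~\ref{key}(iii), its points in $\Col$ are isolated, and at each of them it passes from $\Gamma_-$ to $\Gamma_+$. As $\Gamma_\pm$ are open, there is at most one such point. Each line $\psi=\mathrm{const}$ meets both $\Gamma_-$ and $\Gamma_+$, namely where $|X|\ge X_*$. Hence $\Col$ is a graph, with $\Gamma_\pm$ on the stated sides. No two of its points are comparable, so $\gamma$ is strictly decreasing. The graph is closed, so $\gamma$ is continuous. Finally, $\Col$ lies in the strip of Proposition~\ref{key}(ii). Since $\frac\pi2>1$ and $\kappa>0$, on this strip $\xi\to\mp\infty$ as $\psi\to\pm\infty$. \epf

The segment between two comparable points of $\Gamma_+$ lies in $\Gamma_+$, and likewise for $\Gamma_-$. So on each of these sets $T$ preserves the order, and $\psi\circ h$ is increasing.

\begin{fed}
A \emph{full curve} is a continuous curve in $\Gamma$, parametrized by an open interval, which is strictly increasing for the order $<$ and along which $\xi+\psi$ runs from $-\infty$ to $+\infty$.
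\end{fed}

The coordinate lines are full curves, and so is the curve of ejections $\iota\Col$.

\begin{lemma}\label{cut}
A full curve meets $\Col$ exactly once, and $T$ maps each of the two remaining halves onto a full curve.
\end{lemma}
\pf Along the curve, $\xi-\gamma(\psi)$ increases strictly from $-\infty$ to $+\infty$. So there is exactly one intersection point $z_0$. By symmetry we consider the half in $\Gamma_+$. Its image is increasing. It is therefore full unless $Tz$ converges in $\Gamma$ as $z$ tends to one of the two ends. Suppose that this happens. The points $\hat z=\iota Tz\in\Gamma_+$ satisfy $h\hat z=\iota hz$, and they converge to some $\hat z_\infty\in\Gamma$.

Let first $z$ tend to the upper end. If $\hat z_\infty\notin\Col$, then $z=\iota T\hat z$ converges, which is absurd. If $\hat z_\infty\in\Col$, then $\hat z$ is eventually close, and hence so is $z$. But the strip of Proposition~\ref{key}(ii) meets $\{z>z_0\}$ in a bounded set, which is again a contradiction.

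Now let $z$ decrease to $z_0$, and write $hz=(x,p_x)$ with $x>0$. By Proposition~\ref{key}(ii) and (iii), the three quantities $x$, $p_x$ and $p_x+\frac15\e x^{-1/2}$ are eventually nonincreasing. If $p_x$ were bounded below, then $x$ would stay away from $0$, and $hz$ would converge to a point of $\Sigma$ with $0<X\le\theta$. This is impossible, since $h^{-1}$ is continuous and $z_0\in\Col$. So $p_x\to-\infty$, which means that $\psi(h\hat z)\to+\infty$. On the other hand the points $\hat z$ eventually lie below a fixed point of $\Gamma_+$, so $\psi(h\hat z)$ is bounded above. This contradiction finishes the proof. \epf

Induction on the length of the word now gives the following.

\begin{prop}\label{words}
On every full curve, each finite word of signs is the future of exactly one point.
\end{prop}

For the full curve $\iota\Col$ this says that there is exactly one chord from $\iota\Col$ to $\Col$, that is, one consecutive collision orbit, with any given finite code.

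\subsection{The conjugacy}

If $z<z'$, then $T^nz<T^nz'$ as long as the two futures agree. By Lemma~\ref{graph}, at the first place where they differ the symbol of $z$ is the smaller one, if we count termination as $0$. Hence $F^+(z)\le F^+(z')$.

The finite words give exactly the dyadic rationals in $(-1,1)$. So by Proposition~\ref{words}, along every full curve $F^+$ is continuous and tends to $\pm1$ at the ends. A function on $\R^2$ which is continuous and monotone in each variable is continuous. Therefore $F$ is continuous.

For injectivity we need expansion. The curve $\Col$ is a null set, so $T$ is an invertible transformation of a finite measure space, defined almost everywhere and preserving area. Write $dx\wedge dp_x=\Omega\,d\xi\wedge d\psi$ with $\Omega>0$, and put $Q(V)=\Omega\,d\xi(V)\,d\psi(V)$.

\begin{lemma}\label{exp}
Let $V=(1,1)$ in the coordinates $(\xi,\psi)$. For almost every $z\in\Gamma$,
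$$\liminf_{n\to\infty}\tfrac1n\log Q(DT^n(z)V)>0.$$
\end{lemma}
\pf This is Wojtkowski's argument \cite{wo}. Let $t_{11},\dots,t_{22}>0$ be the entries of $DT(z)$. Since $T$ preserves area, every $W>0$ satisfies
$$Q(DT(z)W)\ge\chi(z)\,Q(W),\qquad\chi=\frac{t_{11}t_{22}+t_{12}t_{21}}{t_{11}t_{22}-t_{12}t_{21}}>1.$$
By Birkhoff's theorem, the time averages of the positive function $\min(1,\log\chi)$ are positive almost everywhere. \epf

\begin{lemma}\label{strict}
If $z<z'$, then $F^+(z)<F^+(z')$.
\end{lemma}
\pf Otherwise $F^+$ is constant on the segment from $z$ to $z'$. At most three sequences have the same value of $F^+$, so two points of the segment have the same future. It is infinite by Proposition~\ref{words}. By Corollary~\ref{pos} their images under $T$ differ in both coordinates, so they span an open rectangle $D$. By monotonicity all points of $D$ have one and the same infinite future.

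Choose a square $K=[-\ell,\ell]^2$ whose complement has less than half the area of $D$. Then $D_n=D\cap T^{-n}K$ has at least half the area of $D$. The map $T^n$ takes each segment in $D$ with direction $V=(1,1)$ to an increasing curve, and the part of such a curve in $K$ has length at most $4\ell$. By Fubini's theorem,
$$\int_{D_n}|DT^nV|\,d\xi\,d\psi$$
is bounded independently of $n$. But on $D_n$ the integrand is at least a fixed positive multiple of $\sqrt{Q(DT^nV)}$. By Lemma~\ref{exp} this tends to infinity almost everywhere on $D$, hence in measure. This is a contradiction. \epf

\begin{prop}\label{homeo}
No future or past has an infinite constant tail, and $F\colon\Gamma\to(-1,1)^2$ is a homeomorphism.
\end{prop}
\pf By Lemma~\ref{strict}, $F^+$ has no maximum or minimum, so it omits the values $\pm1$. Applied to the points $T^nz$ and $T^n\iota z$, this gives the first claim.

For distinct points $z$ and $z'$, either they are comparable or $\iota z$ and $\iota z'$ are. So $F$ is injective by Lemma~\ref{strict}, and it is open by invariance of domain. On the quadrant $\xi,\psi\ge0$ we have
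$$F^+(\xi,\psi)\ge\max\{F^+(\xi,0),F^+(0,\psi)\},$$
which tends to $1$ at infinity. By the symmetries, $|F^+|$ or $|F^-|$ tends to $1$ at infinity in each of the other quadrants. Thus $F$ is proper, and its image is all of $(-1,1)^2$. \epf

Since $T$ moves the first symbol of the future to the past, $F$ conjugates $T$ to the baker's transformation.

\subsection{Ergodicity}

We apply Pesin theory to the smooth flow (\ref{ode}) on $S^1\times S^2$. The flux of its invariant volume through $\Gamma$ is a constant multiple of the area. Hence the $\tau$-time between turning points is integrable, and for almost every $z$ the time needed to reach $T^nz$ grows at most linearly in $n$. Almost every $z$ also returns infinitely often to a compact subset of $\Gamma$. So by Lemma~\ref{exp} the flow has a positive Lyapunov exponent almost everywhere on $M$. As it preserves volume, it has a negative one as well.

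In this situation Pesin's stable manifold and absolute continuity theorems \cite{pe,bp} give the following. For almost every $z\in\Gamma$, the local weak stable and weak unstable manifolds of $z$ cut $\Gamma$ in smooth open arcs $W^s(z)$ and $W^u(z)$ through $z$, with these properties.
\begin{description}
\item[(P1)] Up to a time shift, the orbits through $W^s(z)$ are forward asymptotic to the orbit of $z$, and those through $W^u(z)$ are backward asymptotic to it.
\item[(P2)] Up to a null set, $\Gamma$ is a countable union of compact sets $\Lambda_l$, on each of which the arcs vary continuously and have uniform size. The holonomy along the arcs $W^s(z)$, $z\in\Lambda_l$, between two smooth transversals takes sets of positive length to sets of positive length.
\item[(P3)] A set of full area has full length in $W^u(z)$ for almost every $z$.
\end{description}
We combine this with Hopf's argument and the product structure given by $F$.

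\begin{prop}\label{hopf}
Suppose that $Y\subset\Gamma$ agrees up to null sets with both $(F^+)^{-1}(Y^+)$ and $(F^-)^{-1}(Y^-)$, for Borel sets $Y^\pm$. Then $Y$ or its complement is a null set.
\end{prop}
\pf Let $L^s(z)$ and $L^u(z)$ be the level sets of $F^+$ and $F^-$ through $z$. For almost every $z$ the orbit is recurrent, so by (P1) no orbit through $W^s(z)$ ends in a collision. Thus $F^+$ omits all dyadic values on the connected set $W^s(z)$, and is constant there. So $W^s(z)$ is an open subarc of $L^s(z)$, and likewise $W^u(z)$ is an open subarc of $L^u(z)$. By (P2) there is $r_l>0$ such that, for almost all $z\in\Lambda_l$, these subarcs extend at least a distance $r_l$ to both sides of $z$ in the coordinates $F$.

Choose a $T$-invariant set $\Gamma_0$ of full area on which all this holds, whose points visit some $\Lambda_l$ infinitely often in both time directions, and on which
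\begin{equation}\label{equiv}
F^+(z)\in Y^+\iff z\in Y\iff F^-(z)\in Y^-.
\end{equation}
In the coordinates $F$, the arc $T^{-n}L^u(z)$ has length $2^{1-n}$. For $z\in\Gamma_0$ it is therefore contained in $W^u(T^{-n}z)$ for some $n\ge1$. It follows that $L^u(z)$ is a smooth curve. By (P3), for almost every $z$ the set $\Gamma_0$ has full length in it. By Lemma~\ref{strict} the level sets of $F^-$ are increasing and those of $F^+$ are decreasing. By Corollary~\ref{pos}, the curve $L^u(z)\subset T^nW^u(T^{-n}z)$ even has positive finite slope. So it is transverse to the arcs $W^s$.

Let $z,z'\in\Gamma_0$ be two such points. There are $l$ and $n$ with $2^{1-n}<r_l$, and a set $E\subset\Gamma_0\cap L^u(z)$ of positive length, such that $T^nE\subset\Lambda_l$ and the points of $E$ share their first $n$ symbols. Let $E'\subset L^u(z')$ be the set with $F^+(E')=F^+(E)$. Corresponding points of $T^nE$ and $T^nE'$ have the same value of $F^+$, and their values of $F^-$ differ by less than $r_l$. So they correspond under the holonomy in (P2). Hence $E'$ has positive length and meets $\Gamma_0$.

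We have found points of $\Gamma_0$ on $L^u(z)$ and on $L^u(z')$ with the same value of $F^+$. By (\ref{equiv}), $z\in Y$ if and only if $z'\in Y$. \epf

\noindent\textbf{Proof of Theorem~\ref{main}: }
Every number in $(-1,1)$ has exactly one expansion $\sum a_n2^{-n-1}$ with $a_n=\pm1$ which is either finite, or infinite without constant tail. So by Proposition~\ref{homeo}, the points of $\Gamma$ correspond bijectively to the pairs of an admissible past and an admissible future. Passing to orbits of $T$ gives the bijection in (i). The statement on collisions was proved in Section~3.

The conjugacy in (ii) was obtained from Proposition~\ref{homeo}. At a fixed point of $T^n$ the matrix $DT^n$ has positive entries and determinant $1$. Its trace therefore exceeds $2$, and the orbit is hyperbolic.

For (iii), note that $\{\Gamma_+,\Gamma_-\}$ is a finite generator for $T$ by (ii). By the theorem of Rokhlin and Sinai \cite{rs}, the Pinsker $\sigma$-algebra coincides modulo null sets with both the future tail and the past tail of a finite generator. By Proposition~\ref{hopf} it is trivial, so $T$ is a Kolmogorov automorphism. In particular $T^2$ is ergodic and $T$ has positive entropy.

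Without the identification by reflection, the turning points form $\Gamma\times\{\pm\}$, and the return map is $(z,\pm)\mapsto(Tz,\mp)$. This map is therefore ergodic and has positive entropy. Up to a null set, the flow on $M$ is its suspension, with return time at most $\pi/\sqrt\mu$ between successive crossings and hence bounded between turning points. So the flow is ergodic, and its entropy is positive by Abramov's formula. \epf

\section{Some Remarks}

\begin{rem}
For $\kappa=0$ our cones are the quadrants of Gutzwiller's coordinates $(X,U)$. The function $G$ in (\ref{G}) then vanishes at $\sigma=\pm1$, that is, at the collisions. The factor $\cosh^\kappa\psi$ provides the margin $\kappa\e$ in (\ref{init}), which carries the estimate through the close passages.
\end{rem}

\begin{rem}
The spatial problem with one heavy and two equal light masses is symmetric about the heavy axis. Its orbits with zero angular momentum about this axis lie in planes containing the axis. For $\mu\ge\mu_0$, those of negative energy are therefore classified by Theorem~\ref{main}.
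\end{rem}

\begin{rem}
The size of $\mu$ is used only in Section~4. Finding the optimal $\mu_0$ remains open. The computations in \cite{ch,kss} suggest that it is much smaller than any value our estimates would give.
\end{rem}

\end{document}
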